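\documentclass[12pt]{article}
\title{Flops and singularities of symplectic varieties\\ without $\mathbf{C}^*$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\head}[1]{\par\medskip{\bf #1}. }
\newcommand{\pf}{\par\smallskip{\em Proof}. }
\newcommand{\QED}{ Q.E.D.\par\medskip}

\begin{document}
\maketitle

\section{Introduction}

In [Na 2] Namikawa compared two projective $\Q$-factorial terminalizations of an affine symplectic variety with a good $\C^*$-action. Here we make the comparison over an arbitrary symplectic variety, and without projectivity.

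A variety is an integral separated scheme of finite type over $\C$. Let $(Y,\omega)$ be a symplectic variety in the sense of [Be]. A {\em crepant model} of $Y$ is a {\em proper} birational morphism $f:X\to Y$ from a normal variety with $K_X=f^*K_Y$. We call a diagram of crepant models
$$X\stackrel{f}\longrightarrow Y\stackrel{f'}\longleftarrow X'$$
a {\em generalized flop} if $X\dashrightarrow X'$ is an isomorphism in codimension one and one of the following holds:
\begin{enumerate}
\item[(Q)] $X$ and $X'$ are $\Q$-factorial;
\item[(P)] each of $X$, $X'$ has a relatively ample divisor whose proper transform on the other is $\Q$-Cartier.
\end{enumerate}
Any two $\Q$-factorial terminalizations of $Y$, projective or not, satisfy (Q). An ordinary flop satisfies (P), even when its two sides are neither terminal nor $\Q$-factorial. Our main results on singularities are the following two. Diffeomorphisms of singular spaces are defined in \S 5.

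\head{Theorem 11}{\em Let $X\to Y\leftarrow X'$ be a generalized flop of a quasi-projective symplectic variety. Then there is a diffeomorphism $h:X\to X'$ such that the complex analytic germs $(X,x)$ and $(X',h(x))$ are isomorphic for every $x\in X$.}

\head{Corollary 9}{\em Let $X\to Y\leftarrow X'$ be a generalized flop of any symplectic variety. Then there is a bijection $Z\mapsto Z'$ between the symplectic leaves of $X$ and those of $X'$ such that $Z$ and $Z'$ are birational over $Y$, and the analytic germs of $X$ at points of $Z$ are isomorphic to those of $X'$ at points of $Z'$.}
\medskip

Thus all $\Q$-factorial terminalizations of a symplectic variety have the same singularities, and each singularity occurs along the same number of leaves. Both statements extend to birational minimal models over any quasi-projective base (Corollary 12). They rest on an algebraic deformation:

\head{Theorem 8}{\em Let $X\to Y\leftarrow X'$ be a generalized flop of an affine symplectic variety. Then it is the central fiber of a diagram $\cX\to\cY\leftarrow\cX'$ of proper morphisms of normal varieties, flat over a smooth pointed curve $(T,0)$, such that $\cY$ is affine and}
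\begin{enumerate}
\item[(1)] {\em $\cX$ and $\cX'$ are locally trivial deformations of $X$ and $X'$;}
\item[(2)] {\em both morphisms are isomorphisms over $T-\{0\}$;}
\item[(3)] {\em if $\omega=d\theta$ for an algebraic $1$-form $\theta$ on $Y_\reg$, then all three families are Poisson deformations.}
\end{enumerate}

If $\omega$ has weight $l>0$ for a $\C^*$-action with generating vector field $v$, then $\omega=d(\iota_v\omega)/l$. So Theorem 8 contains [Na 2, Corollary 25]. One would like to have (3) with no hypothesis on $\omega$, but this is false. Example 13 is an affine symplectic fourfold with a projective symplectic resolution, all of whose algebraic Poisson deformations are locally trivial along the central fiber. Nor can the crepant models be allowed to be algebraic spaces (Example 14). We do not know whether quasi-projectivity is needed in Theorem 11.

Let us compare with earlier work. Twistor deformations, and their use in the study of flops, are due to Kaledin [Ka 1], [Ka 3]; Namikawa [Na 2] developed the method for terminal singularities. Without a $\C^*$-action he obtained a deformation over $\C[[t]]$ and showed that smoothness is preserved (Corollaries 30 and 31 there). The relation between the singularities of $X$ and $X'$ was left open, for want of an algebraization. For compact varieties, locally trivial deformation equivalence is proved in [Na 1] and [B-L]. After [N-O], Xu and Zhuang [X-Z] showed that every symplectic singularity is analytically conical. This does not put us in the setting of [Na 2, Corollary 25], because $\Q$-factoriality may be lost on passing to a germ; see [B-G-M-M] for a local comparison under additional hypotheses. Non-projective crepant resolutions are constructed in [K-S], where the question whether such resolutions are diffeomorphic is mentioned. By the uniqueness of symplectic structures on a germ, proved in an appendix of [X-Z], the isomorphisms of germs in our results may be taken to be symplectic. We make no other use of [X-Z].

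The paper is arranged as follows. In \S 2 we collect some facts on crepant models. In \S 3 we construct twistor deformations by gluing, and we compare them for models which need not be terminal or projective. In \S 4 we algebraize. Since the generic fiber may have non-isolated singularities, the algebraization theorem of Elkik [El] does not apply. Instead we express local triviality by the existence of \'etale local retractions onto $X$, a condition which survives Artin--Popescu approximation. In \S 5 we reduce the quasi-projective case to the affine one by a symplectic version of Jouanolou's device [Jo], and we construct $h$. The two examples are in \S 6.

\section{Symplectic varieties}

A symplectic variety has rational Gorenstein, hence canonical, singularities [Be]. A crepant model $f:X\to Y$ is again symplectic, with a form that we still denote by $\omega$, and $Rf_*\cO_X=\cO_Y$. We normalize Poisson brackets so that $dp\wedge dq$ gives $\{p,q\}=1$. We use three known results.

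\smallskip
(a) Put $\Sing^0X=X$, and let $\Sing^{k+1}X$ be the reduced singular locus of $\Sing^kX$. The connected components of the smooth schemes $\Sing^kX-\Sing^{k+1}X$ are the {\em symplectic leaves} of $X$. Their tangent spaces are spanned by Hamiltonian vector fields [Ka 2, Theorem 2.3]. In particular the analytic germ of $X$ is constant along a leaf.

(b) The functorial resolution $\pi:\tilde X\to X$ is a projective morphism which is an isomorphism over $X_\reg$, and every local vector field on $X$ lifts to $\tilde X$ [G-K-K, Corollary 4.7].

(c) Reflexive differential forms can be pulled back functorially along all morphisms between klt varieties, compatibly with the usual pull-back on regular loci [Ke, Theorem 5.2].

\head{Lemma 1}{\em Let $f:X\to Y$ be a crepant model. The image of an $f$-exceptional prime divisor has codimension two. Each leaf of $X$ is generically finite over its image.}

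\pf Let $Z\subset X$ be an irreducible subvariety, and let $\omega_Z$ be the pull-back of $\omega$ to a small smooth open subset of $Z$. By (c), $\omega_Z$ comes from an open subset of $f(Z)$. So $\operatorname{rank}\omega_Z\le\dim f(Z)$. If $Z$ is a divisor, this rank is $\dim X-2$, which gives the first assertion.

Let $Z$ be a leaf and let $F$ be a component of $\pi^{-1}(Z)$ dominating $Z$. The Hamiltonian vector field $v_a$ of a local function $a$ lifts to $\tilde X$. The lift is tangent to $F$, and its contraction with $\omega$ is $\pm da$. Restricting to $F$ and using (c), we get $\iota_{v_a}\omega_Z=\pm da|_Z$ for all $a$. Hence $\omega_Z$ is non-degenerate.\QED

\head{Lemma 2}{\em Let $Y$ be affine, and let $X_1,\dots,X_r$ be crepant models which are isomorphic in codimension one. Then there is an open subset of $Y$ over which they are all isomorphic to one variety $U$, such that each $X_i-U$ has codimension $\ge2$ and $H^1(U,\cO_U)=0$.}

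\pf Localize at a point of $Y$ of codimension $\le2$. The $X_i$ become normal schemes of dimension $\le 2$ with the same prime divisors. A curve on the normalized graph of $X_i\dashrightarrow X_j$ which is contracted on one side is then contracted on both, which is impossible. So the $X_i$ are isomorphic outside a closed set $\Sigma\subset Y$ of codimension $\ge3$. By Lemma 1 the inverse images of $\Sigma$ contain no divisor. Since $Y$ is Cohen--Macaulay,
$H^1(U,\cO_U)=H^1(Y-\Sigma,\cO_Y)=H^2_\Sigma(Y,\cO_Y)=0$.\QED

\head{Lemma 3}{\em Let $Y$ be affine, $X$ a $\Q$-factorial crepant model, and $V\subset X$ an affine open subset. Then $V$ is an open subset, over $Y$, of a projective $\Q$-factorial crepant model which is isomorphic to $X$ in codimension one.}

\pf By [B-C-H-M, Corollary 1.4.3], any set of exceptional divisors of discrepancy zero over a quasi-projective canonical variety is the set of exceptional divisors of a projective $\Q$-factorial model. Let $X_0\to Y$ be such a model for the exceptional divisors of $X$.

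The complement of $V$ has pure codimension one, so it is the support of an effective Cartier divisor $D$. Let $D_0$ be its proper transform on $X_0$. For small rational $\epsilon>0$ the pair $(X_0,\epsilon D_0)$ is klt, and $K_{X_0}\sim0$. By [B-C-H-M, Theorem 1.2] it has a log canonical model over $Y$, namely
$$X_1=\Proj\bigoplus_{k\ge0}H^0(X_0,kD_0)=\Proj\bigoplus_{k\ge0}H^0(X,kD).$$
The map $X_0\dashrightarrow X_1$ extracts no divisor, so $X_1$ is a crepant model of $Y$. The non-vanishing locus in $X_1$ of the section defining $D$ is $\Spec\Gamma(V,\cO_V)=V$.

Now let $X_2\to X_1$ be a projective $\Q$-factorial model extracting exactly the divisors of $X$ which are contracted on $X_1$. None of their centers meets $V$. So $X_2\to X_1$ is small over $V$, and is an isomorphism there because $V$ is $\Q$-factorial.\QED

\section{Twistor deformations}

In this section $Y$ is affine. Let $X$ be a crepant model, so that $H^i(X,\cO_X)=0$ for $i>0$. We give a construction of Kaledin's twistor deformation (cf.\ [Ka 3]) in which local triviality is visible.

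Grade the sheaf $\cR=\cO_X[[t]][z,z^{-1}]$ by the powers of $z$, and give it the Poisson bracket
$$\{az^k,bz^l\}=(\{a,b\}+l\,b\,\partial_ta-k\,a\,\partial_tb)z^{k+l},\qquad a,b\in\cO_X[[t]].$$
Thus $\{t,z\}=z$, and $t$, $z$ commute with $\cO_X$. Over $X_\reg$ this is the bracket of the symplectic form $\omega+dt\wedge dz/z$. Let $\cG$ be the sheaf of graded $\C[[t]]$-linear Poisson automorphisms of $\cR$ which induce the identity on $\cR_0/t\cR_0=\cO_X$. For $\phi\in\cG$ write $\phi(z)=u_\phi z$. For $k\geq 1$ let $\cG_k$ consist of the $\phi$ with $u_\phi\equiv1\bmod t^k$.

\head{Lemma 4}{\em The map $\phi\mapsto u_\phi$ is a bijection $\cG\to\cO_X[[t]]^*$. The $\cG_k$ are normal subgroups, $\cG=\varprojlim\cG/\cG_k$ and $\cG/\cG_1=\cO_X^*$. Moreover $\cG_k/\cG_{k+1}\cong\cO_X$ is central in $\cG/\cG_{k+1}$.}

\pf Put $u=u_\phi$. For $b\in\cO_X$, the condition $\{\phi(b),uz\}=0$ reads
$$\partial_t\phi(b)=u^{-1}\{u,\phi(b)\}.$$
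For any unit $u$, this equation has a unique solution with $\phi(b)\equiv b\bmod t$. The solution respects products and brackets, since $u^{-1}\{u,\cdot\}$ is a derivation of both. This gives the bijection. The equation also shows that $\cG_k$ acts trivially on $\cR_0/t^{k+1}$. Hence $\cG_k$ is the kernel of the action on $\cR/t^k$. The other assertions now follow from $u_{\phi\psi}=\phi(u_\psi)u_\phi$.\QED

Let $L$ be a line bundle on $X$, given by a cocycle on a finite affine covering $\{U_i\}$. Since $H^2(X,\cO_X)=0$, Lemma 4 allows us to lift this cocycle step by step to $\cG$. Gluing the sheaves $\cR|_{U_i}$ by the lift, we obtain in degree $0$ a formal Poisson deformation $\fX$ of $X$ over $\C[[t]]$, which is trivial as a flat deformation on each $U_i$. In degree $1$ we obtain a line bundle $\mathfrak L$ on $\fX$ extending $L$. We call $\fX$ the {\em twistor deformation} associated with $L$. By Lemma 4 again, over an open set $U$ with $H^1(U,\cO_U)=0$ any two lifts of $L|_U$ are isomorphic.

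An element of $\cG$ acts on $\cO_X[[t]]$ as the exponential of a series $\sum_{k\ge1}t^kv_k$ of vector fields. By (b) this action lifts to $\tilde X$. So the same cocycle defines a formal deformation $\tilde\fX$ of $\tilde X$, with a morphism $\tilde\fX\to\fX$. Its charts give retractions $\psi_i:\tilde\fX|_{\pi^{-1}(U_i)}\to\pi^{-1}(U_i)$ and generators $z_i$ of $\mathfrak L$. Write $z_j=u_{ij}z_i$. Since $\cG$ preserves $\omega+dt\wedge dz/z$, we have
\begin{equation}\label{key}
\psi_i^*\omega-\psi_j^*\omega=dt\wedge d\log u_{ij}.
\end{equation}
This is an identity of $t$-adically continuous $2$-forms over $\C$. It holds over $X_\reg$, and hence on all of $\tilde\fX$.

Put $A=\Gamma(\fX,\cO_\fX)$. It is $t$-adically complete and has no $t$-torsion. Since $H^1(X,\cO_X)=0$, we have $A/tA=\Gamma(Y,\cO_Y)$. Hence $A$ is a normal domain and a quotient of a ring
$$\hat P=\C[x_1,\dots,x_m][[t]].$$
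We put $Y_\infty=\Spec A$ and $Y_\eta=\Spec A[1/t]$. Every line bundle on $X$ extends to $\fX$, and likewise for $\tilde X$, because $H^2(\cO)=0$.

Suppose that $X$ is projective over $Y$. Then by [EGA, III, 5.4.1 and 5.4.5] the morphism $\tilde\fX\to\fX$ is the $t$-adic completion of a morphism $\tilde X_\infty\to X_\infty$ of projective $A$-schemes. These schemes are normal, integral and flat over $\C[[t]]$. For both $\tilde X_\infty\to X_\infty$ and $X_\infty\to Y_\infty$, the direct image of the structure sheaf is the structure sheaf.

The next result is due to Kaledin for smooth $X$ and to Namikawa for terminal $X$ [Na 2, Proposition 29]. We adapt their argument.

\head{Proposition 5}{\em If $L$ is ample, then $X_\infty\to Y_\infty$ is an isomorphism over $Y_\eta$.}

\pf It is enough to show that the fibers over the closed points of $Y_\eta$ are finite. Suppose not. The ring $A[1/t]$ is an affinoid algebra, so its closed points have residue fields finite over $\C((t))$. After a finite extension we obtain a homomorphism $A\to\C[[s]]$ with $t\mapsto s^e$, a smooth projective curve $C$ over $\C((s))$, and an $A$-morphism $C\to\tilde X_\infty$ on which the extension of $L$ has positive degree. Extend this morphism to a regular projective model $\mathcal C$ of $C$ over $\C[[s]]$ whose special fiber has normal crossing support.

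Let $\mathfrak C$ be the $s$-adic completion of $\mathcal C$. Let $\hat\Omega^p$ be its sheaf of continuous $p$-forms over $\C$. Then $\mathcal F=\hat\Omega^1/\cO\,ds$ is the completion of $\Omega^1_{\mathcal C/\C[[s]]}$. At a closed point of $\mathfrak C$ there are formal coordinates with $s=x^ay^b$, $a\ge1$. There the kernel and cokernel of
$$ds\wedge:\mathcal F\to\hat\Omega^2$$
are Koszul cohomology modules of $(\partial_xs,\partial_ys)$. So they are killed by $s=a^{-1}x\,\partial_xs$. Therefore the kernel of $H^1(\mathfrak C,\mathcal F)\to H^1(\mathfrak C,\hat\Omega^2)$ is killed by $s^2$.

Let $c\in H^1(\mathfrak C,\mathcal F)=H^1(\mathcal C,\Omega^1_{\mathcal C/\C[[s]]})$ be the class of $\{d\log u_{ij}\}$. The pull-back of (\ref{key}) to $\mathfrak C$ shows that $es^{e-1}c$ lies in this kernel. So $c$ vanishes in $H^1(C,\Omega^1_{C/\C((s))})$. But it is the first Chern class of a line bundle of positive degree, a contradiction.\QED

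\head{Proposition 6}{\em A generalized flop $X\to Y\leftarrow X'$ is the special fiber of a diagram of proper morphisms $X_\infty\to Y_\infty\leftarrow X'_\infty$, flat over $\C[[t]]$, which are isomorphisms over $Y_\eta$. Here $Y_\infty$ comes from a twistor deformation of a projective crepant model, and the completions of $X_\infty$ and $X'_\infty$ are twistor deformations of $X$ and $X'$.}

\pf (i) Let $X_1,\dots,X_r$ be projective crepant models which are isomorphic in codimension one. Assume that each $X_i$ has an ample divisor $L_i$ which is Cartier on all the $X_j$. Let $\fX_i$ be the twistor deformation of $X_i$ associated with $L=L_1$, and take $U$ as in Lemma 2.

Since $H^1(U,\cO_U)=0$, we can identify each $\fX_i|_U$ with $\fX_1|_U$. For the same reason, the extensions of $L_i$ to $\fX_i$ and to $\fX_1$ are isomorphic over $U$. A line bundle on $\fX_i$ is locally $\cO_{X_i}[[t]]$, so its sections over $U$ extend uniquely to $X_i$. Hence all the $\fX_i$ have the same ring of functions $A$, and
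$$X_{i,\infty}=\Proj\bigoplus_{k\ge0}\Gamma(X_{1,\infty},\mathcal L_i^{\otimes k}),$$
where $\mathcal L_i$ is the extension of $L_i$ to $X_{1,\infty}$. By Proposition 5, after inverting $t$ this graded ring is the symmetric algebra of an invertible $A[1/t]$-module. So each $X_{i,\infty}\to Y_\infty$ is an isomorphism over $Y_\eta$. This settles case (P).

(ii) In case (Q), cover $X$ and $X'$ by finitely many non-empty affine open sets $U_i$, and embed each $U_i$ in a projective model $X_i$ by Lemma 3. Apply (i), with $L$ Cartier also on $X$ and $X'$, and with $U$ common to $X$, $X'$ and all the $X_i$. We construct $X_\infty$; the construction of $X'_\infty$ is the same. From now on $i$ runs over the covering of $X$.

Let $\fX$ be the twistor deformation of $X$ associated with $L$, and identify $\fX|_U$ with $\fX_1|_U$. Extending functions from $U\cap U_i$ to $U_i$, we get isomorphisms $\fX|_{U_i}\cong\fX_i|_{U_i}$ over $A$. Consider the open subscheme
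$$X_i^\circ=X_{i,\infty}-(X_i-U_i)=Y_\eta\cup U_i .$$
For $x\in U_i$, the map $\cO_{X_i^\circ,x}\to\cO_{\fX,x}$ is faithfully flat. So a fraction $a/b$ with $a,b\in A$ lies in $\cO_{X_i^\circ,x}$ if and only if $a\in b\,\cO_{\fX,x}$. This condition does not depend on $i$. Therefore the birational maps $X_i^\circ\dashrightarrow X_j^\circ$ identify the open subsets $Y_\eta\cup(U_i\cap U_j)$. By gluing we obtain an integral scheme $X_\infty$ of finite type over $A$, with generic fiber $Y_\eta$ and completion $\fX$.

(iii) It remains to show that $X_\infty$ is separated and proper over $A$. Let $\Gamma$ be the closure of $Y_\eta$ in the fiber product of the $X_{i,\infty}$ over $Y_\infty$. Let $\Gamma'$ be the closure of $Y_\eta$ in $\Gamma\times_{Y_\infty}X_\infty$. The part of $\Gamma'$ over $X_i^\circ$ is isomorphic to the inverse image of $X_i^\circ$ under $\Gamma\to X_{i,\infty}$. Hence $\Gamma'\to X_\infty$ is proper and surjective, and $p:\Gamma'\to\Gamma$ is a local isomorphism.

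The special fiber $\Gamma'_0$ is proper over $X$, and so over $Y$. Thus $\Gamma'_0\to\Gamma_0$ is proper, and therefore finite \'etale. As $Y_\infty$ is normal, $\Gamma\to Y_\infty$ has connected fibers, so $\Gamma_0$ is connected. Over the generic point of $Y$, both $\Gamma_0$ and $\Gamma'_0$ have exactly one point. So the covering has degree one, and $p$ is an isomorphism. Thus the proper $A$-scheme $\Gamma$ maps properly onto $X_\infty$. It follows that $X_\infty$ is separated [St, Tag 09MQ] and universally closed over $A$.\QED

\section{Algebraization}

We use Popescu's theorem [Po] in the following form. If $R$ is an excellent ring and $t\in R$, then the $t$-adic completion $\hat R$ is a filtered colimit of smooth $R$-algebras. A section modulo $t^n$ of a smooth algebra lifts over an \'etale neighborhood of $\{t=0\}$ [St, Tag 07M7]. Together these give:

\smallskip
(AP) {\em Let $B\to\hat R$ be an $R$-homomorphism with $B$ of finite type, and let $n\ge1$. Then there are an \'etale $R$-algebra $R'$ with $R'/t^n=R/t^n$ and an $R$-homomorphism $B\to R'$ which agrees with the given one modulo $t^n$.}
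\smallskip

The ring $\hat P$ is the $t$-adic completion of $P=\C[x_1,\dots,x_m,t]$, and it is itself excellent [Va].

Approximation preserves algebraic equations, but not equations involving the derivations $\partial/\partial x_k$ of $\hat P$. So it does not preserve Poisson structures in general. The next lemma avoids this difficulty when $\omega$ is exact. In it, $\Omega^p_{\,\cdot\,/\C[t]}$ denotes ordinary K\"ahler forms, with no continuity imposed.

\head{Lemma 7}{\em Assume that $\omega=d\theta$, and let $Y_\infty$ come from a twistor deformation of a projective crepant model $X$. Then there are an open set $O_\infty\subset Y_\infty$ containing $Y_\reg$ and a closed form $\varpi\in\Gamma(O_\infty,\Omega^2_{Y_\infty/\C[t]})$ which restricts to $\omega$ on $Y_\reg$.}

\pf (i) By (c), $\theta$ extends to $\tilde X$. By (\ref{key}), the continuous $1$-forms
$$\alpha_{ij}=\psi_i^*\theta-\psi_j^*\theta-t\,d\log u_{ij}$$
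on $\tilde\fX$ are closed. Their pull-backs to $\tilde X$ vanish. Integrating with respect to $t$ in a chart, we find unique $b_{ij}\in t\cO_{\tilde\fX}$ with $\alpha_{ij}=db_{ij}$. The $b_{ij}$ form a cocycle and $H^1(\tilde\fX,\cO)=0$, so $b_{ij}=b_i-b_j$ with $b_i\in t\cO_{\tilde\fX}$.

The forms $\theta_i=\psi_i^*\theta-db_i$ restrict to $\theta$ on $\tilde X$ and satisfy $\theta_i-\theta_j=t\,d\log u_{ij}$. Regarded as forms relative to $\C[[t]]$, they define a $t$-connection on $\mathfrak L$, that is, a splitting of $t$ times its Atiyah extension. By [EGA, III, 5.1.4] we get a $t$-connection on the corresponding line bundle $\mathcal L$ on $\tilde X_\infty$. It takes values in the coherent sheaf $\mathcal F$ whose completion is the sheaf of continuous relative $1$-forms.

(ii) The derivations $\partial/\partial x_k$ give a decomposition
$$\Omega^1_{\hat P/\C[t]}=\Big(\bigoplus_k\hat P\,dx_k\Big)\oplus K .$$
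We have $K/tK=0$, and $K$ is flat by Popescu's theorem. Embed $\tilde X_\infty$ in a projective space over $\hat P$, with ideal sheaf $I$. The K\"ahler differentials of this projective space over $\C[t]$ restrict on $\tilde X_\infty$ to $\mathcal E\oplus(K\otimes_{\hat P}\cO)$, with $\mathcal E$ locally free of finite rank.

The map $I/I^2\to\mathcal E$ is injective with cokernel $\mathcal F$. Indeed this can be checked after completion, and $\tilde\fX$ is smooth over $\C[[t]]$. So we have an exact sequence
$$0\to K\otimes_{\hat P}\cO_{\tilde X_\infty}\to\Omega^1_{\tilde X_\infty/\C[t]}\to\mathcal F\to0 .$$
By flatness, $H^1(\tilde X_\infty,K\otimes\cO)=K\otimes H^1(\tilde X_\infty,\cO)=0$. Hence our $t$-connection lifts to one with values in $\Omega^1_{\tilde X_\infty/\C[t]}$.

Its local connection forms $\vartheta_i$ differ by forms $t\,d\log u$, which are closed relative to $\C[t]$. Since $K/tK=0$, they restrict to $\theta$ on $\tilde X$. So the $d\vartheta_i$ glue to a closed form $\varpi$ which restricts to $\omega$. Finally, $\tilde X_\infty\to Y_\infty$ is finite, hence an isomorphism, over a neighborhood of $Y_\reg$.\QED

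We say that a deformation $\cX\to(T,0)$ of $X$ is {\em locally trivial} if $\cX$ is covered by \'etale morphisms $\cV_i\to\cX$ such that each $\cV_i$ has an \'etale $T$-morphism to $X\times T$, and the two morphisms agree on the central fiber.

\head{Theorem 8}{\em Let $X\to Y\leftarrow X'$ be a generalized flop of an affine symplectic variety. Then it is the central fiber of a diagram $\cX\to\cY\leftarrow\cX'$ of proper morphisms of normal varieties, flat over a smooth pointed curve $(T,0)$, such that $\cY$ is affine and}
\begin{enumerate}
\item[(1)] {\em $\cX$ and $\cX'$ are locally trivial deformations of $X$ and $X'$;}
\item[(2)] {\em both morphisms are isomorphisms over $T-\{0\}$;}
\item[(3)] {\em if $\omega$ is exact, then all three families are Poisson deformations.}
\end{enumerate}
{\em For any given $n$, the diagram can be chosen to agree with that of Proposition 6 modulo $t^n$, where $t$ is an \'etale coordinate on $T$ vanishing only at $0$.}

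\pf We start from Proposition 6. Whatever is done for $X$ below is done at the same time for $X'$.

(i) Cover $X\subset X_\infty$ by finitely many affine open sets $V_i\subset X_\infty$ such that the formal deformation is trivial on $U_i=V_i\cap X$. A trivialization gives a $\C$-algebra homomorphism from $\cO(U_i)$ to the $t$-adic completion of $\cO(V_i)$, which is the identity modulo $t$. Apply (AP) with $R=\cO(V_i)$ and $B=R\otimes_\C\cO(U_i)$. We get an affine scheme $V'_i$, \'etale over $V_i$ and with special fiber $U_i$, and a retraction
$$\rho_i:V'_i\to U_i .$$

(ii) Write each of the rings $A$ and $\cO(V'_i)$ as $\hat P[w]/(g_1,\dots,g_q)$, where $w$ is a finite set of variables. Choose finitely many generators of the module of relations among the $g_j$ modulo $t$. Since these rings have no $t$-torsion, the generators lift to relations
\begin{equation}\label{rel}
\textstyle\sum_jr_{kj}g_j=0\quad\text{in }\hat P[w].
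\end{equation}

The diagram $X_\infty\to Y_\infty\leftarrow X'_\infty$, the morphisms $V'_i\to X_\infty$ and $\rho_i$, and the presentations with the relations (\ref{rel}) are data of finite presentation over $\hat P$. By [EGA, IV, \S 8 and 17.7.8] they are defined over a finitely generated $P$-subalgebra $B\subset\hat P$. We may assume that, already over $B$, the two morphisms of the diagram are proper and become isomorphisms after inverting $t$, and the morphisms from the $V'_i$ are \'etale. If $\omega$ is exact, we add to the data the open set $O_\infty$ and the closed form $\varpi$ of Lemma 7. This is possible because the de Rham complex over $\C[t]$ commutes with filtered colimits of rings.

By (AP) there is a $P$-homomorphism $B\to P'$ which agrees with $B\subset\hat P$ modulo $t^n$, where $P'$ is \'etale over $P$ and $P'/t^n=P/t^n$. Base change gives schemes of finite type over $\mathbf A^1=\Spec\C[t]$ and morphisms
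$$\cX\to\cY\leftarrow\cX',\qquad\cV_i\to\cX,\qquad\rho_i:\cV_i\to U_i .$$
They agree with the old ones modulo $t^n$, and they have the properties just listed.

(iii) We claim that $\cY$ and the $\cV_i$ have no $t$-torsion. Their rings have the form $P'[w]/(g'_j)$. Suppose $ta=\sum c_jg'_j$. Modulo $t$, the vector $(c_j)$ is a relation among the $g_j$. After subtracting a combination of the images of the relations (\ref{rel}), we may assume that $t$ divides all the $c_j$. Then $a\in(g'_j)$, as claimed.

Thus $\cV_i$ is flat over $\mathbf A^1$ along $t=0$, and $(\rho_i,t):\cV_i\to U_i\times\mathbf A^1$ is an isomorphism on the central fibers. So it is \'etale along the central fiber. Replace $\cV_i$ by the open set where it is \'etale.

The images of the $\cV_i$ cover an open neighborhood of $X$ in $\cX$. By properness, the complement of this neighborhood maps onto a closed subset of $\cY$ disjoint from $Y$. Any closed subset disjoint from $Y$ can be removed by inverting a function on $\cY$ which is $1$ modulo $t$. After doing so, $\cX$ and $\cX'$ are locally trivial, and hence normal and flat. The scheme $\cY$ is normal and flat along $Y$ by the claim, and elsewhere because it is isomorphic to $\cX$ there. We keep only its connected component containing $Y$.

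Let $T$ be the normalization of $\mathbf A^1$ in the algebraic closure of $\C(t)$ in $\C(\cY)$. Then $\cY\to\mathbf A^1$ factors through $T$, and $Y$ maps to a point $0$. Since the fiber $Y$ is reduced, $T\to\mathbf A^1$ is \'etale at $0$. Shrinking $T$ around $0$, we obtain (1) and (2), with irreducible fibers.

(iv) If $\omega$ is exact, we also have an open set $O\subset\cY$ containing $Y_\reg$, and a closed relative $2$-form on $O$ extending $\omega$. Shrink $O$ so that it is smooth over $T$ and the form is non-degenerate. The components of $\cY-O$ which meet $Y$ do so inside $\Sing Y$, so they have codimension $\ge2$. We remove the other components as in (iii). By normality the Poisson bracket on $O$ extends to $\cY$. It also extends to $\cX$ and $\cX'$, since they are normal and have no exceptional divisors over $\cY$.\QED

\head{Corollary 9}{\em Let $X\to Y\leftarrow X'$ be a generalized flop of any symplectic variety. Then there is a bijection $Z\mapsto Z'$ between the symplectic leaves of $X$ and those of $X'$ such that $Z$ and $Z'$ are birational over $Y$, and the analytic germs of $X$ at points of $Z$ are isomorphic to those of $X'$ at points of $Z'$.}

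\pf It is enough to match, for each scheme point $y\in Y$, the leaves whose generic points lie over $y$. So we may assume that $Y$ is affine, and use Theorem 8.

Fix $k$, and let $N$ and $N'$ be the normalizations of $\Sing^k\cX$ and $\Sing^k\cX'$. By local triviality they are flat over $T$, and the central fiber $N_0$ is the normalization of $\Sing^kX$. So the components of $N_0$ correspond birationally to the leaves in $\Sing^kX-\Sing^{k+1}X$.

The schemes $N$ and $N'$ coincide over $T-\{0\}$. Hence their proper morphisms to $\cY$ have the same Stein factorization $\bar N\to\cY$. Here $\bar N$ is normal and $N\to\bar N\leftarrow N'$ are birational. By Lemma 1, no component of $N_0$ or $N'_0$ is contracted. So both morphisms give bijections on the components of the central fibers, and are isomorphisms at their generic points. This defines $Z\mapsto Z'$, together with birational maps over $Y$.

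Let $x\in Z$ and $x'\in Z'$ be general corresponding points. Take a point $p\in\bar N$ with $t\neq0$, close to their common image. In a local trivialization $X\times T$ of $\cX$ at $x$, the point $p$ lies in $Z\times T$. So the germ of the fiber $\cY_t$ at $p$ is the germ of $X$ at a point of $Z$. In the same way it is the germ of $X'$ at a point of $Z'$.\QED

\section{General cases}

We now use the classical topology. A map between subsets of complex spaces is $C^\infty$ if, in local holomorphic embeddings into affine spaces, it is the restriction of a $C^\infty$ map. A {\em diffeomorphism} is a bijection which is $C^\infty$ together with its inverse.

Proper locally trivial families can be trivialized by integrating vector fields (cf.\ [A-V]). Our families are not proper, and their fibers need not be homeomorphic. We shall therefore let the time of integration vary from point to point.

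Call a real vector field on a reduced complex space {\em admissible} if it is locally given by a differential equation $\dot p=\sum c_k(p)v_k(p)$, where the $v_k$ are holomorphic vector fields and the $c_k$ are complex-valued $C^\infty$ functions.

\head{Lemma 10}{\em An admissible vector field has a $C^\infty$ local flow. The analytic germ of the space is constant, up to isomorphism, along each trajectory.}

\pf Embed the space locally in $\C^n$ and extend the $v_k$ and $c_k$. Let $\gamma(s)$ be a trajectory of the extended field which starts on the subspace. It is also a trajectory of the time-dependent holomorphic field $\sum c_k(\gamma(s))v_k$. This field preserves the ideal of the subspace. So its flow consists of local biholomorphisms preserving the subspace. Hence $\gamma$ stays on the subspace, and the germs along $\gamma$ are isomorphic.\QED

\head{Theorem 11}{\em Let $X\to Y\leftarrow X'$ be a generalized flop of a quasi-projective symplectic variety. Then there is a diffeomorphism $h:X\to X'$ such that $(X,x)\cong(X',h(x))$ as complex analytic germs for every $x\in X$.

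Moreover, let $\Delta\subset Y$ be the closed set over which $f$ or $f'$ is not an isomorphism, and let $O$ be an open neighborhood of $\Delta$. Then $h$ can be chosen equal to $(f')^{-1}\circ f$ outside $f^{-1}(O)$.}

\pf (i) {\em Reduction to an affine variety.} Choose sections of an ample line bundle whose non-vanishing loci are affine and cover $Y$. They define an affine morphism $Y\to\PP^r$. Let $M$ be the cotangent bundle of the dual projective space, and write its points as $(a,\zeta)$, with $\zeta$ a covector at $a$. Put
$$Q=\{(b,(a,\zeta))\in\PP^r\times M:\ \textstyle\sum a_kb_k\neq0\},\qquad W=Y\times_{\PP^r}Q .$$
The variety $Q$ is smooth and affine, so $W$ is affine. On the other hand $W$ is open in $Y\times M$, so it is symplectic. The diagram
$$X\times_YW\to W\leftarrow X'\times_YW$$
is a generalized flop; in case (Q), note that $M$ is covered by affine spaces. Let $\cX\to\cW\leftarrow\cX'$ be its deformation given by Theorem 8. Since $Q$ is smooth and affine, after replacing $\cW$ by an \'etale neighborhood of $W$ we can extend $W\to Q$ to a morphism $\lambda:\cW\to Q$.

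Complex conjugation gives a $C^\infty$ section $b\mapsto(b,(\bar b,0))$ of $Q\to\PP^r$. Let $G\subset Q$ be its image, and put
$$Y^+=\{w\in\cW:\ \lambda(w)\in G,\ t(w)\in\mathbf R\}.$$
Let $X^+\subset\cX$ be the inverse image of $Y^+$. The projections identify $Y^+\cap\{t=0\}$ with $Y$, and $X^+\cap\{t=0\}$ with $X$, diffeomorphically. In this way we regard $Y$, $X$ and likewise $X'$ as closed subsets of $\cW$, $\cX$ and $\cX'$.

(ii) {\em Vector fields.} Near a point $x\in X$, local triviality identifies $\cX$ with an open subset of $X\times M\times T$, by the identity on the central fiber. Let $F$ be a local submersion from $Q$ to $\mathbf R^{4r}$ with zero set $G$. As $G$ is a section, the restriction of $(F\circ\lambda,t)$ to $\{x\}\times M\times T$ is a local diffeomorphism at our point. So near this point there is a $C^\infty$ combination $\xi_x$ of the coordinate vector fields of $M\times T$ with
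$$\xi_x(F\circ\lambda)=0,\qquad\xi_x(t)=1 .$$

Patch the $\xi_x$ by a partition of unity. We get an admissible field $\xi$ on a neighborhood of $X$ in $\cX$, with $\xi(t)=1$. Two choices of $F$ differ by a matrix of $C^\infty$ functions. So for each $F$, the vector $\xi(F\circ\lambda)$ is locally a $C^\infty$ matrix times $F\circ\lambda$. Hence the flow $\Phi_s$ of $\xi$ preserves $X^+$.

Construct $\xi'$ on $\cX'$ in the same way. By properness there is an open neighborhood $\mathcal N$ of $Y$ in $\cW$ over which both fields are defined. We restrict them to the inverse images of $\mathcal N$.

(iii) {\em A common transversal.} Take a locally finite family of $C^\infty$ functions $\chi_k\ge0$ $(k\ge1)$ on $\mathcal N$ with compact supports, vanishing on $Y-O$, such that $\sum\chi_k\le1$ everywhere and $\sum\chi_k>0$ on $\Delta$. The inverse images of the supports in $\cX$ and $\cX'$ are compact. So we can choose $c_k>0$ such that $c_k|\xi\chi_k|$ and $c_k|\xi'\chi_k|$ are at most $2^{-k-1}$, and such that both flows exist for $|s|\le2c_k$ at all points over the support of $\chi_k$.

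Put $\epsilon=\sum c_k\chi_k$. Then $|\xi\epsilon|\le1/2$, and $\Phi_s(p)$ exists for $|s|\le2\epsilon(p)$. The same holds for $\xi'$. Define
$$H=\{w\in Y^+\cap\mathcal N:\ t(w)=\epsilon(w)\}.$$
This set does not meet $\Delta$. So $\cX\to\cW$ and $\cX'\to\cW$ are finite, hence isomorphisms, over a neighborhood of $H$. We regard $H$ as a subset of both $\cX$ and $\cX'$.

Let $x\in X$. Along the trajectory $\Phi_s(x)$, the function $t-\epsilon$ has derivative at least $1/2$, and its value at $s=0$ is $-\epsilon(x)$. So it has exactly one zero $s=\tau(x)$, and $0\le\tau(x)\le2\epsilon(x)$. By the implicit function theorem $\tau$ is $C^\infty$. The map
$$g:X\to H,\qquad g(x)=\Phi_{\tau(x)}(x)$$
has the $C^\infty$ inverse $p\mapsto\Phi_{-t(p)}(p)$, which is defined because $t(p)=\epsilon(p)$. Similarly $\xi'$ gives a diffeomorphism $g':X'\to H$. We put $h=(g')^{-1}\circ g$. Over $Y-O$ we have $\epsilon=0$, so $h=(f')^{-1}\circ f$ there.

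(iv) By Lemma 10 and local triviality,
$$(X,x)\times(\C^{2r+1},0)\cong(\cW,g(x))\cong(X',h(x))\times(\C^{2r+1},0).$$
Direct factors of complex analytic germs can be cancelled [H-M]. Therefore $(X,x)\cong(X',h(x))$.\QED

\head{Corollary 12}{\em Let $X$ and $X'$ be $\Q$-factorial terminal symplectic varieties, projective over a quasi-projective variety $S$ and birational over $S$. Then there is a diffeomorphism $X\to X'$ preserving the analytic germs. The conclusion of Corollary 9 also holds, with $S$ in place of $Y$.}

\pf It is enough to decompose the birational map into flops. This is standard (cf.\ [Kaw]), and we recall the argument. The map is an isomorphism in codimension one [K-M, Theorem 3.52]. Let $D$ be the proper transform on $X$ of an effective ample divisor on $X'$. By [B-C-H-M, Corollary 1.4.2], a minimal model program with scaling for $(X,\epsilon D)$ over $S$ terminates. Since $D$ is movable, no step contracts a divisor. The last model has a small morphism to the $\Q$-factorial variety $X'$, so it is $X'$. Each step $X_i\to Y_i\leftarrow X_{i+1}$ consists of small morphisms. Hence $Y_i$ is a quasi-projective symplectic variety, and the step is a generalized flop.\QED

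\section{Examples}

\head{Example 13}Let $\bar S\subset\PP^3$ be a smooth quintic surface, so that $h^{2,0}(\bar S)=4$. There are only countably many subspaces of $H^2(\bar S,\C)$ defined over $\Q$. So we can choose a holomorphic $2$-form $\sigma_1\neq0$ such that every such subspace containing $\sigma_1$ contains $H^{2,0}(\bar S)$. Let $\sigma_2$ be a holomorphic $2$-form not proportional to $\sigma_1$.

The surface $S=\{\sigma_1\ne0\}$ is affine. Put $Y=\mathrm{Sym}^2S$, and let $\omega_k$ be the form on $Y_\reg$ induced by $\sigma_k$. Then $(Y,\omega_1)$ is an affine symplectic variety, and $\mathrm{Hilb}^2S$ is a projective symplectic resolution of it.

\head{Claim}{\em Let $\cY\to(T,0)$ be a Poisson deformation of $Y$ over a smooth curve, with $\cY$ affine of finite type. Then it is analytically trivial as a flat deformation at each point of $Y$. In particular, $\cY_t$ is singular for all $t$ near $0$.}

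\pf We may assume that $\cY$ is a normal variety. Let $\cV\subset\cY$ be the smooth locus of $\cY\to T$. The locus in $\cV$ where the bracket degenerates is a divisor which misses $Y_\reg$. Its closure therefore misses $Y$, and we remove it. Then $\omega_1$ extends to a closed relative $2$-form $\tilde\omega_1$ on $\cV$.

(i) We first show that, after a finite base change and shrinking $T$, the form $\omega_2$ also extends to a closed relative $2$-form $\tilde\omega_2$ on $\cV$.

Apply semistable reduction [K-M, Theorem 7.17] to a projective compactification of $\cV$ over $T$ whose boundary is a Cartier divisor. We get a smooth variety $\bar\cV$, projective over $T$, with reduced central fiber $E$. If $D$ is the horizontal part of the inverse image of the boundary, then $E+D$ has simple normal crossings. Let $E_1\subset E$ be the component birational to $Y$. Let $V\subset E_1$ be the complement of $D$ and of the other components of $E$.

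Let $H^2_{\lim}$ be the limit mixed Hodge structure on the second cohomology of the fibers of $\bar\cV-D$. By [S-Z, \S 5], the direct image on $T$ of $\Omega^2_{\bar\cV/T}(\log(E+D))$ is locally free, and its fiber at $0$ is $F^2H^2_{\lim}$. Moving cycles from $V$ to the nearby fibers defines, by duality, a rational map of vector spaces
$$r:H^2_{\lim}\to H^2(V),$$
that is, a linear map defined over $\Q$. On logarithmic forms it is the restriction to $E_1$. It is a morphism of mixed Hodge structures: on the double complex $A^{p,q}$ of [S-Z] it is the projection to $q=0$ followed by the residue along $E_1$, and this preserves both filtrations.

If a $2$-cycle $\gamma$ on $V$ moves to a cycle $\gamma_t$ homologous to zero, then $\int_\gamma\omega_1=\lim_{t\to0}\int_{\gamma_t}\tilde\omega_1=0$. Hence $[\omega_1]\in\operatorname{im}r$. The natural map $H^2(\bar S)\to H^2(\mathrm{Sym}^2\bar S)\to H^2(V)$ is defined over $\Q$ and sends $\sigma_k$ to $[\omega_k]$. By the choice of $\sigma_1$, we get $[\omega_2]\in\operatorname{im}r$.

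The form $\omega_2$ is holomorphic on $E_1$, since $E_1$ is birational to $\mathrm{Hilb}^2\bar S$. By strictness, $[\omega_2]\in r(F^2H^2_{\lim})$. So, after shrinking $T$, there is a relative logarithmic $2$-form $\tilde\omega_2$ on $\bar\cV$ whose restriction to $V$ has class $[\omega_2]$. Logarithmic forms on a projective manifold are closed and are determined by their classes [De, 3.2.13 and 3.2.14]. Hence $\tilde\omega_2$ is closed on the fibers and restricts to $\omega_2$. It is regular in codimension one on $\cV$, and so it is regular on $\cV$.

(ii) Take local coordinates on $S$, and write a point of $Y$ near the diagonal as $\{u+v,u-v\}$ with $u\in\C^2$ and $v\in\C^2/\pm1$. We have $\C^2/\pm1=\{x_1^2+x_2^2+x_3^2=0\}$. By the Morse lemma with parameters, $\cY$ is locally given by
$$x_1^2+x_2^2+x_3^2=g(u,t),\qquad g(u,0)=0 .$$
We must show that $g=0$; this is not affected by the base change in (i). Suppose $g\neq0$. Moving to a nearby point of the diagonal, we may assume that $g$ is a power of $t$ times a unit.

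On the surfaces where $(u,t)$ is constant, write
$$\tilde\omega_k=F_k(x,u,t)\,\frac{dx_1\wedge dx_2}{x_3}.$$
By normality, $F_k$ extends holomorphically across $x=0$. If $\varphi_k$ is the coefficient of $\sigma_k$ in our coordinates, then $\omega_k$ restricts to $(\varphi_k(u+v)+\varphi_k(u-v))\,dv_1\wedge dv_2$ where $u$ is constant. So $F_k(0,u,0)=c\,\varphi_k(u)$, with a constant $c\neq0$ independent of $k$.

For $t\ne0$ consider the vanishing cycle $\delta_{u,t}=\sqrt{g(u,t)}\cdot S^2$, where $S^2\subset\mathbf R^3$ is the unit sphere. As $t\to0$,
$$\int_{\delta_{u,t}}\tilde\omega_k=\sqrt{g(u,t)}\,\big(4\pi c\,\varphi_k(u)+o(1)\big).$$
For fixed $t$ these cycles are homologous, up to sign, in the smooth part of $\cY_t$, and the forms are closed. So the ratio of the two integrals does not depend on $u$. Letting $t\to0$, we find that $\sigma_2/\sigma_1=\varphi_2/\varphi_1$ is constant. This is a contradiction.\QED

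By Proposition 6 and Theorem 8, this $Y$ has a formal Poisson smoothing, and it has an algebraic flat smoothing. By the Claim it has no algebraic Poisson smoothing. So the $\C^*$-action cannot simply be deleted from [Na 2, Corollary 25], or from the equivalence between crepant resolutions and Poisson smoothings in [Na 3], if Poisson deformations are understood algebraically.

\head{Example 14}Let $\mu^{-1}(0)$ be the scheme of quadruples of $3\times3$ matrices with $[A_1,B_1]+[A_2,B_2]=0$. Its affine quotient by $GL(3)$ is a locally factorial terminal symplectic variety of dimension $20$ ([B-S, \S 6], following [K-L-S]). Let $Y$ be the open subset of representations which are either simple, or a sum $S_1\oplus S_2$ of simple representations of dimensions $1$ and $2$.

At such a sum, the \'etale local model [CB, \S 4] is the product of $\C^{14}$ and the Hamiltonian reduction of
$$\mathrm{Ext}^1(S_1,S_2)\oplus\mathrm{Ext}^1(S_2,S_1)=T^*\C^4$$
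by $\C^*$. This reduction is the closure $\bar{\cO}$ of the minimal nilpotent orbit of $\mathfrak{sl}(4)$.

Consider the representations over $Y$ with no one-dimensional subrepresentation. They form an open set on which $PGL(3)$ acts freely. Let $X$ be the quotient algebraic space. In the local model, our condition says that the component in $\mathrm{Ext}^1(S_1,S_2)$ is non-zero. So $X\to Y$ is \'etale locally the Springer resolution $T^*\PP^3\times\C^{14}\to\bar{\cO}\times\C^{14}$.

Thus $X$ is smooth, and it is proper and crepant over $Y$. But $Y$ is singular and is its own $\Q$-factorial terminalization. Hence Theorems 8 and 11 and Corollary 9 fail in case (Q) if algebraic spaces are admitted as crepant models.

\begin{thebibliography}{B-C-H-M}
\small
\bibitem[A-V]{AV} E. Amerik, M. Verbitsky: Contraction centers in families of hyperk\"ahler manifolds, Selecta Math. {\bf 27} (2021).
\bibitem[B-L]{BL} B. Bakker, C. Lehn: The global moduli theory of symplectic varieties, J. Reine Angew. Math. {\bf 790} (2022), 179--265.
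\bibitem[Be]{Be} A. Beauville: Symplectic singularities, Invent. Math. {\bf 139} (2000), 541--549.
\bibitem[B-S]{BS} G. Bellamy, T. Schedler: Symplectic resolutions of quiver varieties, Selecta Math. {\bf 27} (2021).
\bibitem[B-G-M-M]{BGMM} V. Bertini, A. Grossi, M. Mauri, E. Mazzon: Terminalizations of quotients of compact hyperk\"ahler manifolds by induced symplectic automorphisms, \'Epijournal G\'eom. Alg\'ebrique {\bf 9} (2025), Art. 14.
\bibitem[B-C-H-M]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan: Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010), 405--468.
\bibitem[CB]{CB} W. Crawley-Boevey: Normality of Marsden--Weinstein reductions for representations of quivers, Math. Ann. {\bf 325} (2003), 55--79.
\bibitem[De]{De} P. Deligne: Th\'eorie de Hodge II, Publ. Math. IH\'ES {\bf 40} (1971), 5--57.
\bibitem[El]{El} R. Elkik: Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, Ann. Sci. \'Ecole Norm. Sup. {\bf 6} (1973), 553--603.
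\bibitem[EGA]{EGA} A. Grothendieck, J. Dieudonn\'e: \'El\'ements de g\'eom\'etrie alg\'ebrique III, IV, Publ. Math. IH\'ES {\bf 11}, {\bf 28}, {\bf 32}.
\bibitem[G-K-K]{GKK} D. Greb, S. Kebekus, S. Kov\'acs: Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties, Compos. Math. {\bf 146} (2010), 193--219.
\bibitem[H-M]{HM} H. Hauser, G. M\"uller: The cancellation property for direct products of analytic space germs, Math. Ann. {\bf 286} (1990), 209--223.
\bibitem[Jo]{Jo} J.-P. Jouanolou: Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique, Lecture Notes in Math. {\bf 341} (1973), 293--316.
\bibitem[Ka 1]{Ka1} D. Kaledin: Symplectic resolutions: deformations and birational maps, arXiv:math/0012008.
\bibitem[Ka 2]{Ka2} D. Kaledin: Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. {\bf 600} (2006), 135--156.
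\bibitem[Ka 3]{Ka3} D. Kaledin: On the coordinate ring of a projective Poisson scheme, Math. Res. Lett. {\bf 13} (2006), 99--107.
\bibitem[K-L-S]{KLS} D. Kaledin, M. Lehn, C. Sorger: Singular symplectic moduli spaces, Invent. Math. {\bf 164} (2006), 591--614.
\bibitem[K-S]{KS} D. Kaplan, T. Schedler: Nonprojective crepant resolutions of quiver varieties, arXiv:2505.08624.
\bibitem[Kaw]{Kaw} Y. Kawamata: Flops connect minimal models, Publ. RIMS {\bf 44} (2008), 419--423.
\bibitem[Ke]{Ke} S. Kebekus: Pull-back morphisms for reflexive differential forms, Adv. Math. {\bf 245} (2013), 78--112.
\bibitem[K-M]{KM} J. Koll\'ar, S. Mori: Birational geometry of algebraic varieties, Cambridge Univ. Press, 1998.
\bibitem[Na 1]{Na1} Y. Namikawa: On deformations of $\Q$-factorial symplectic varieties, J. Reine Angew. Math. {\bf 599} (2006), 97--110.
\bibitem[Na 2]{Na2} Y. Namikawa: Flops and Poisson deformations of symplectic varieties, Publ. RIMS {\bf 44} (2008), 259--314; corrections and addendum, arXiv:2601.01131.
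\bibitem[Na 3]{Na3} Y. Namikawa: Poisson deformations of affine symplectic varieties, Duke Math. J. {\bf 156} (2011), 51--85.
\bibitem[N-O]{NO} Y. Namikawa, Y. Odaka: Canonical torus action on symplectic singularities, arXiv:2503.15791.
\bibitem[Po]{Po} D. Popescu: General N\'eron desingularization and approximation, Nagoya Math. J. {\bf 104} (1986), 85--115.
\bibitem[St]{St} The Stacks Project, stacks.math.columbia.edu.
\bibitem[S-Z]{SZ} J. Steenbrink, S. Zucker: Variation of mixed Hodge structure I, Invent. Math. {\bf 80} (1985), 489--542.
\bibitem[Va]{Va} P. Valabrega: On the excellent property for power series rings over polynomial rings, J. Math. Kyoto Univ. {\bf 15} (1975), 387--395.
\bibitem[X-Z]{XZ} C. Xu, Z. Zhuang: Stable degeneration, non-degenerate forms, and Kaledin's conjecture (with an appendix by H. Guenancia), arXiv:2606.02401.
\end{thebibliography}

\end{document}
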